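\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}}
\def\GH{\mathcal{G}H}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\fb{\mathfrak{b}}
\def\fp{\mathfrak{p}}
\def\rS{\mathsf{S}}
\def\rW{\mathsf{W}}
\def\rE{\mathsf{E}}
\def\rN{\mathsf{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sq}{Sq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Integral Augmentations \\ Come from Generating Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every graded integer-valued augmentation of the Chekanov--Eliashberg DGA of a Legendrian link in standard contact $\R^3$ is realized by a linear at infinity generating family. It follows that the generating family homologies of a link are exactly its linearized contact homologies when the coefficients are $\Z$, $\Z_2$ or $\Z_3$. The case of $\Z_2$ answers a question of Fuchs and Rutherford. For every other nonzero commutative ring we give a knot for which the two sets differ. The main step lifts the filtered complexes of an augmentation to filtered spectra, with no assumption on the degrees of Reeb chords.
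\end{abstract}

\tableofcontents

\section{Introduction}

A Legendrian link $\ell$ in $(\R^3,\ker(dz-y\,dt))$ has two families of homology groups of quite different origin. An augmentation $\eps$ of the Chekanov--Eliashberg DGA \cite{Ch} with values in a commutative ring $R$ gives the linearized contact homology $H^\eps_*(\ell;R)$, defined by counting disks. A generating family $F$, that is, a family of functions whose critical values trace out the front of $\ell$, gives the generating family homology $\GH_*(F;R)$ of Traynor and Pushkar \cite{Tr,JTr,FR}, defined using sublevel sets. Throughout, augmentations are graded and generating families are linear at infinity. Letting $\eps$ and $F$ vary produces two sets of isomorphism classes of graded modules, both invariant under Legendrian isotopy. Fuchs and Rutherford compared them modulo $2$.

\bigskip
\noindent{\bf Theorem} (\cite[Theorem 5.3]{FR}) {\it Every Legendrian knot $\ell$ satisfies $\{\GH_*(F;\Z_2)\}\subset\{H^\eps_*(\ell;\Z_2)\}$.}
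\bigskip

They asked whether this inclusion is an equality. We determine the left-hand side for all coefficients. Call an augmentation {\it integral} if it takes values in $\Z$.

\bigskip
\noindent{\bf Theorem \ref{main}} {\it Let $\ell$ be a Legendrian link with a Maslov potential. For every generating family $F$ there is an integral augmentation $\eps$, and for every integral augmentation $\eps$ there is a generating family $F$, such that $\GH_*(F;R)\cong H^\eps_*(\ell;R)$ for all commutative rings $R$.}
\bigskip

This leads to a complete answer to the question over any ring.

\bigskip
\noindent{\bf Theorem \ref{rings}} {\it If $R$ is $\Z$, $\Z_2$ or $\Z_3$, then every Legendrian link with a Maslov potential satisfies
\[
\{\GH_*(F;R)\}=\{H^\eps_*(\ell;R)\},
\]
where $\eps$ runs over all $R$-valued augmentations. For every other nonzero commutative ring there is a Legendrian knot for which the left-hand side is a proper subset of the right-hand side.}
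\bigskip

The algebraic side of the problem is well understood. The Morse complex sequences of Pushkar and Henry \cite{H} imitate the Morse complexes of a generating family, and their equivalence classes correspond to homotopy classes of augmentations \cite{HR1}. Over a field, augmentations are also equivalent to constructible sheaves \cite{NRSSZ}. Shende's preprint \cite{Sh} expresses generating family homology as the endomorphisms of such a sheaf. It also announced a converse to the theorem of Fuchs and Rutherford, using ideas from the proof of the $h$-cobordism theorem. We do not rely on that preprint.

Handle theory meets a difficulty here, and later work stresses that homotopical obstructions separate Morse complex sequences from actual functions \cite{AI}. A critical point of index $i$ can be lowered past one of index $j$ only if an attaching map in the stable stem $\pi^s_{i-j-1}$ vanishes. When $i-j\geq2$ the Morse complex does not record this map. It depends on choices made at earlier crossings, and it is not determined by homology: the smash square of the mod $2$ Moore spectrum has the homology of a wedge of two Moore spectra, but does not split.

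The closest earlier result is due to Courte and Shende \cite{CS}. In all dimensions they classify generating families by sheaves of spectra together with tangential data. Their Theorem 2 implies that a simple sheaf over $\Z$, with a lift of its microlocalization, lifts to spectra {\it provided that all Reeb chords have degree at most $1$}. Our main new ingredient is a lifting theorem for links in $\R^3$ with no degree hypothesis. In the terminology of Section 3 it reads as follows.

\bigskip
\noindent{\bf Theorem \ref{lift}} {\it The diagram of chain complexes of any integral augmentation is the diagram of chains of a simple diagram of spectra.}
\bigskip

We prove existence only. No uniqueness of the lift or of the generating family is asserted.

\paragraph{Overview of the paper:} Section 2 fixes conventions and states the results we quote. Section 3 encodes an augmentation as a diagram of complexes indexed by the regions of a front, and computes linearized homology from it. Section 4 does the same for a generating family. Together they give the integral version of the theorem of Fuchs and Rutherford. Section 5 proves Theorem \ref{lift}. Section 6 turns a diagram of spectra into a generating family and completes Theorem \ref{main}. Section 7 treats other coefficient rings.

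\section{Survey of known results}

\subsection{Plat fronts and the Chekanov--Eliashberg DGA}\label{dga}

Fronts are drawn in the $(t,z)$-plane. Every link comes with a {\it Maslov potential} $\mu$: an integer is assigned to each strand, and at a cusp the upper strand has value one greater than the lower. For a knot, $\mu$ is unique up to a constant if it exists. If it does not exist, the knot has no generating family and we do not consider it.

After a Legendrian isotopy the front $L$ is a {\it plat}. This means that $n$ left cusps lie on one vertical line, $n$ right cusps lie on another, and the crossings $q_1,\dots,q_m$ occur between these lines at increasing values of $t$. Choose $t_0<\dots<t_m$ between the two lines so that $q_r$ lies between $t_{r-1}$ and $t_r$. Over each $t_r$, number the strands $1,\dots,2n$ from the top. Whenever $q_r$ is under discussion, $k$ and $k+1$ denote the strands that it interchanges.

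We use the DGA $(\cA,\partial)$ over $\Z$ of Ng's resolution \cite{Ng} of $L$, with a base point on the loop at each right cusp. Signs are as in \cite[Section 2.2]{NRSSZ}; at a crossing of even degree we take the bottom and right quadrants to be the negative ones. The generators are the $q_r$, a generator $z_j$ of degree $1$ for each right cusp, and invertible base point variables $\tau_j$ of degree $0$. The degree of $q_r$ is the potential of strand $k$ minus that of strand $k+1$ over $t_{r-1}$.

For $i<j$ let $a^r_{ij}\in\cA$ count the partial disks that start at a left cusp and end on the line $t=t_r$ between strands $i$ and $j$; compare \cite{Si} and \cite[Section 6]{NRSSZ}. Then $a^0_{2j-1,2j}=1$ and the other $a^0_{ij}$ vanish. For $i<k$ and $j>k+1$,
\begin{equation}\label{rec}
\begin{aligned}
a^r_{ik}&=a^{r-1}_{i,k+1}+a^{r-1}_{ik}q_r, & a^r_{i,k+1}&=a^{r-1}_{ik},\\
a^r_{k+1,j}&=a^{r-1}_{kj}-(-1)^{|q_r|}q_ra^{r-1}_{k+1,j},\quad & a^r_{kj}&=a^{r-1}_{k+1,j}.
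\end{aligned}
\end{equation}
Also $a^r_{k,k+1}=0$, and the remaining entries are unchanged. After inverting some of the $\tau_j$, the differential is
\begin{equation}\label{diff}
\partial q_r=a^{r-1}_{k,k+1},\qquad \partial z_j=\tau_j+a^m_{2j-1,2j}.
\end{equation}

These formulas have a convenient restatement. Let $\cV$ be the free left dg $\cA$-module with basis $e^0_1,\dots,e^0_{2n}$, graded by $\mu$, with differential $\nabla e^0_{2j-1}=e^0_{2j}$, $\nabla e^0_{2j}=0$. Define further bases by
\begin{equation}\label{basis}
e^r_k=e^{r-1}_{k+1},\qquad e^r_{k+1}=e^{r-1}_k-q_re^{r-1}_{k+1},\qquad e^r_i=e^{r-1}_i\quad(i\neq k,k+1).
\end{equation}
The Leibniz rule, (\ref{rec}) and (\ref{diff}) give
\begin{equation}\label{nabla}
\nabla e^r_i=\sum_{j>i}a^r_{ij}e^r_j.
\end{equation}
The same disk count applies if additional left cusps are inserted between the crossings. Each of them adds to $\cV$ a summand with basis $g,g'$ and $\nabla g=g'$.

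An {\it augmentation} is a unital ring map $\eps\colon\cA\to R$ that vanishes in nonzero degrees and satisfies $\eps\partial=0$. Thus it is a choice of values $\eps(q_r)$, zero unless $|q_r|=0$, for which every $\eps(a^{r-1}_{k,k+1})$ is zero and every $\eps(a^m_{2j-1,2j})$ is a unit. Specialize each $\tau_j$ to $\eps(\tau_j)$, and let $I$ be the kernel of $\eps$ in the resulting $R$-algebra. The {\it linearized complex} $M^\eps=I/I^2$ has basis $\hat q_r=q_r-\eps(q_r)$, $z_j$, and its homology is $H^\eps_*(\ell;R)$. If $\eps$ is integral, we write $H^\eps_*(\ell;R)$ for the homology of $M^\eps\otimes R$.

\begin{theorem}[\cite{Ch,ENS}; see {\cite[Section 2]{NRSSZ}}]\label{invH}
The set $\{H^\eps_*(\ell;R)\}$, taken over all $R$-valued augmentations, does not depend on the base points and is a Legendrian isotopy invariant of $(\ell,\mu)$.
\end{theorem}

\subsection{Generating families}

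Let $F\colon\R^N\times\R\to\R$ be smooth, write $f_t=F(\cdot,t)$, and suppose that $0$ is a regular value of $\partial F/\partial x$. We call $F$ a {\it generating family} for $\ell$ if $(x,t)\mapsto(t,\partial F/\partial t,F)$ maps the set $\{\partial F/\partial x=0\}$ diffeomorphically onto $\ell$. We require that $F=x_1$ outside a compact set. We also require that the Morse index on each strand be $\mu+s$ for one constant $s$, which is automatic for knots.

Put $w(x,y,t)=f_t(x)-f_t(y)$, choose $\delta>0$ so that $w$ has no critical values in $(0,\delta]$, and define
\[
\GH_j(F;R)=H_{j+N+1}(w\geq\delta,\,w=\delta;R).
\]

\begin{theorem}[\cite{JTr,STr,TTr}]\label{invG}
The set $\{\GH_*(F;R)\}$ is a Legendrian isotopy invariant of $(\ell,\mu)$.
\end{theorem}

\begin{proposition}[{\cite[Section 6]{FR}}]\label{tame}
After composition with a diffeomorphism of $\R^{2N+1}$, the function $w$ is a nonzero linear function outside a compact set.
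\end{proposition}

We use Alexander duality in the following form. If a closed smooth domain $U\subset\R^d$ agrees with a half-space outside a compact set, then linking numbers identify $\widetilde H_j(U)$ with $\widetilde H^{d-1-j}(\R^d\setminus U)$. This reduces to the usual statement by intersecting $U$ with a large ball.

\subsection{Births, deaths, and pseudoisotopy}

Consider functions $f\colon\R^N\to\R$ equal to $x_1$ outside a compact set, and compactly supported deformations of them. A {\it slab} is a set $f^{-1}[a,c]$ with $a,c$ regular values. We quote three facts from \cite{Mi,Ce,La}.

\smallskip
(M1) In a slab without critical points, a deformation supported in the interior, with a single birth, creates critical points of any prescribed indices $\lambda+1$ and $\lambda$.

\smallskip
(M2) Suppose that a slab has simply connected boundary components and has no integral homology relative to the lower one. Suppose that it contains exactly two critical points, of indices $\lambda+1$ and $\lambda$, with $3\leq\lambda\leq N-4$. Then a deformation supported in the interior, with a single death, removes them.

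\smallskip
(M3) If $N\geq6$ and $f$ has no critical points, then $f$ can be deformed to $x_1$ through functions without critical points. This is Cerf's pseudoisotopy theorem for the disk.

\section{Relations between augmentations, diagrams, and the linearized complex}

In Sections 3--5, $L$ is a fixed plat front and coefficients are integers unless otherwise stated.

\subsection{Diagrams on the regions of a front}

Add to $L$ a horizontal ray going left from each left cusp and one going right from each right cusp. The components of the complement are the {\it regions}. Each has the form
\[
\rho=\{(t,z)\mid t\in I_\rho,\ l_\rho(t)<z<u_\rho(t)\}
\]
for an open interval $I_\rho$. Let $\Pi_r$ be the set of regions meeting the line $t=t_r$. We order it from bottom to top and regard it as a simplex. The regions below, to the left of, to the right of, and above $q_r$ are denoted $\rS,\rW,\rE,\rN$. Put
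\[
\Pi_r^\circ=\Pi_{r-1}\setminus\{\rW\}=\Pi_r\setminus\{\rE\},\qquad \cN_r=\Pi_0\cup\dots\cup\Pi_r,\qquad\cN=\cN_m.
\]
A set of regions is a simplex of the ordered simplicial complex $\cN$ exactly when some vertical line meets all of them.

A {\it diagram} $Y$ of spectra, or of chain complexes, is a homotopy coherent diagram of shape $\cN$. Formally, it is a simplicial map from $\cN$ to the stable $\infty$-category of spectra, or to the derived $\infty$-category of $\Z$ \cite{Lu}. Strictly commuting systems of maps $Y_\rho\to Y_{\rho'}$, $\rho<\rho'$, are examples. We write $Y_{\rho'}/Y_\rho$ for the cofiber.

The complex $\cN_r$ is the union of $\cN_{r-1}$ and $\Pi_r$ along the face $\Pi_r^\circ$. So diagrams on these two pieces can be {\it glued} along any equivalence of their restrictions to $\Pi_r^\circ$. Likewise, maps of diagrams can be glued along any homotopy.

\begin{definition}
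{\rm A diagram $Y$ is {\it simple} if the following conditions hold.

(S1) If $\rho<\rho'$ are consecutive in some $\Pi_r$ and are separated by a strand of potential $\mu$, then $Y_{\rho'}/Y_\rho$ is the $\mu$-fold suspension of the sphere spectrum $\Sph$ (respectively, of $\Z$).

(S2) At every crossing, $Y_\rE/Y_\rS\to Y_\rN/Y_\rW$ is an equivalence.

(S3) $Y_\rho\simeq0$ for every unbounded region $\rho$.}
\end{definition}

This is a combinatorial form of the rank one sheaves of \cite{STZ}.

\begin{lemma}\label{extend}
{\rm(i)} Any two simple diagrams are equivalent over $\Pi_0$.

{\rm(ii)} Let $Y,Y'$ be diagrams on $\cN_r$ and let $\varphi$ be an equivalence between them over $\cN_{r-1}$. Suppose that some equivalence $Y_\rE/Y_\rS\simeq Y'_\rE/Y'_\rS$ commutes up to homotopy with the maps to $Y_\rN/Y_\rS\simeq Y'_\rN/Y'_\rS$. Then $\varphi$ extends over $\cN_r$.
\end{lemma}

\paragraph{Proof.} A diagram on a simplex is determined by its consecutive arrows. Over $\Pi_0$, every second term is zero by (S3) and the others are given by (S1). This proves (i). An extension from $\Pi_r^\circ$ to $\Pi_r$ is a factorization $Y_\rS\to Y_\rE\to Y_\rN$ of the given arrow. This factorization is recovered from $Y_\rE/Y_\rS\to Y_\rN/Y_\rS$ by pulling back along $Y_\rN\to Y_\rN/Y_\rS$, which proves (ii). \hfill$\square$

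\subsection{From an augmentation to a diagram and back}

Let $\eps$ be an integral augmentation. Tensoring $\cV$ with $\Z$ along $\eps$ gives a complex $(C,d)$ with bases $\bar e^r_1,\dots,\bar e^r_{2n}$. For $\rho\in\Pi_r$ let $C^\eps_\rho\subset C$ be spanned by the $\bar e^r_i$ with strand $i$ below $\rho$. By (\ref{basis}) this does not depend on $r$, and by (\ref{nabla}) it is a subcomplex. The resulting strict diagram $C^\eps$ is simple. Condition (S3) holds at the right end because the $\eps(a^m_{2j-1,2j})$ are units.

If only $\eps(q_1),\dots,\eps(q_r)$ have been chosen, subject to $\eps(\partial q_i)=0$ for $i\leq r$, the same construction gives a diagram on $\cN_r$.

\begin{proposition}\label{aug}
Every simple diagram $Y$ of chain complexes is equivalent to $C^\eps$ for some integral augmentation $\eps$.
\end{proposition}

\paragraph{Proof.} Start with Lemma \ref{extend}(i), and suppose that $Y\simeq C^\eps$ over $\cN_{r-1}$. Then $Y_\rN/Y_\rS$ is identified with the complex spanned by $\bar e^{r-1}_k$ and $\bar e^{r-1}_{k+1}$, whose differential is $\eps(a^{r-1}_{k,k+1})$. By (S1) and (S2), a suitable generator of the homology of $Y_\rE/Y_\rS$ maps to the class of a homogeneous cycle $\bar e^{r-1}_k-c\,\bar e^{r-1}_{k+1}$. Hence $\eps(a^{r-1}_{k,k+1})=0$, and $c=0$ unless $|q_r|=0$. Set $\eps(q_r)=c$ and apply Lemma \ref{extend}(ii). At the right end, (S3) shows that each $\eps(a^m_{2j-1,2j})$ is a unit. \hfill$\square$

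\subsection{The linearized complex}

Let $Y$ be a strict diagram of bounded below complexes of free abelian groups. Its derived endomorphisms $\Ext^*(Y,Y)$ are the cohomology of the total complex
\begin{equation}\label{ext}
\prod_{\sigma\in\cN}\Hom(Y_{\min\sigma},Y_{\max\sigma})[-\dim\sigma],
\end{equation}
with the simplicial coboundary as the second differential. They depend only on the equivalence class of $Y$, and do not change when $Y$ is shifted. Over a field, the following formula is a consequence of \cite{NRSSZ}.

\begin{proposition}\label{lch}
$H^\eps_j(\ell;\Z)\cong\Ext^{1-j}(C^\eps,C^\eps)$.
\end{proposition}

\paragraph{Proof.} Let $\fb_r\subset\End C$ be the subcomplex of maps preserving $C^\eps_\rho$ for all $\rho\in\Pi_r$. Define $\fp_r$ in the same way using $\Pi_r^\circ$, for $1\leq r\leq m$. Define $\fp_{m+1}$ using the unbounded regions of $\Pi_m$. Write $\phi(\bar e_i)=\sum\phi_{ij}\bar e_j$. Then $\fb_r$ consists of the upper triangular matrices in the basis $\bar e^r$. In $\fp_r$ the entry $\phi_{k+1,k}$ is also allowed, in either of the bases $\bar e^{r-1},\bar e^r$. In $\fp_{m+1}$ the entries $\phi_{2j,2j-1}$ are also allowed, in the basis $\bar e^m$.

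The inclusions in $C^\eps$ are split in each degree. So the parts of (\ref{ext}) over $\Pi_r$ and $\Pi_r^\circ$ are quasi-isomorphic to $\fb_r$ and $\fp_r$. The complex $\fp_{m+1}$ is acyclic, since the successive quotients of the filtration defining it are contractible. By Mayer--Vietoris, $\Ext^{1-j}(C^\eps,C^\eps)$ is therefore the $j$-th homology of the cone of
\[
\Theta\colon\bigoplus_{r=0}^m\fb_r\longrightarrow\bigoplus_{r=1}^{m+1}\fp_r.
\]
Here $\Theta$ is the inclusion $\fb_r\subset\fp_{r+1}$ minus the inclusion $\fb_r\subset\fp_r$, the latter being omitted for $r=0$. Filtering by $r$ shows that $\Theta$ is injective and that its cokernel has successive quotients $\fp_r/\fb_{r-1}$. We identify this cokernel with $M=M^\eps$.

Let $a\mapsto\eps(a)+a^{\rm lin}$ be the dg algebra map from $\cA$ to the square zero extension $\Z\oplus M$. Using the basis $e^0$, the corresponding extension of scalars of $\cV$ is the direct sum of complexes $C\oplus(M\otimes C)$. Write the image of $e^r_i$ as $\bar e^r_i+\Gamma_r(\bar e^r_i)$. This defines maps $\Gamma_r\colon C\to M\otimes C$ of degree $0$, with $\Gamma_0=0$. Formulas (\ref{basis}) and (\ref{nabla}) give:

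\smallskip
(a) $\Gamma_r-\Gamma_{r-1}$ sends $\bar e^{r-1}_k$ to $-\hat q_r\otimes\bar e^{r-1}_{k+1}$ and kills the other $\bar e^{r-1}_i$.

(b) The boundary of $\Gamma_r$ in the complex $\Hom(C,M\otimes C)$ has matrix $((a^r_{ij})^{\rm lin})$ in the basis $\bar e^r$. This matrix is strictly upper triangular and its $(k,k+1)$ entry is zero.

\smallskip\noindent
Define $\Gamma_{m+1}$ by requiring that $\Gamma_{m+1}-\Gamma_m$ send $\bar e^m_{2j-1}$ to $-z_j\otimes\bar e^m_{2j}$ and kill $\bar e^m_{2j}$, for all $j$. By (\ref{diff}), the boundary of $\Gamma_{m+1}$ is strictly upper triangular in the basis $\bar e^m$, and its $(2j-1,2j)$ entries are zero.

The graded trace is an isomorphism of complexes
\[
\Hom(C,M\otimes C)\cong\Hom(\End C,M),\qquad\Gamma\mapsto\Big(\phi\mapsto\sum\pm\phi_{ji}\Gamma_{ij}\Big).
\]
Let $h_r$ correspond to $\Gamma_r$. The descriptions of the boundaries show that $h_r$ is a chain map on $\fp_r$ for $1\leq r\leq m+1$. By (a) and the definition of $\Gamma_{m+1}$, the difference $h_r-h_{r-1}$ vanishes on $\fb_{r-1}$. It maps $\fp_r/\fb_{r-1}$ isomorphically onto $\Z\hat q_r$, or onto the span of the $z_j$ if $r=m+1$. Since $h_0=0$, the sum of the $h_r$ is a chain map from the cokernel of $\Theta$ to $M$. Filter $M$ by the spans of $\hat q_1,\dots,\hat q_r$. Our map respects the filtrations and is an isomorphism on successive quotients, so it is an isomorphism. \hfill$\square$

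\section{Generating family homology and the diagram of sublevel sets}\label{sub}

Let $F$ be a generating family whose front is $L$. For each region choose a smooth function $\gamma_\rho$ on $I_\rho$ with graph in $\rho$. Let $J_\rho\subset I_\rho$ be the smallest closed interval containing all the $t_r$ that lie in $I_\rho$.

The hypersurfaces $\{F=\gamma_\rho(t),\ t\in J_\rho\}$ are disjoint and are transverse to the fibers $\R^N\times\{t\}$. Choose a vector field $\partial_t+\zeta$ tangent to all of them, with $\zeta$ tangent to the fibers. Outside a compact set we take $\zeta=\theta(x_1,t)\partial/\partial x_1$ with $\theta$ compactly supported. Its flow is an isotopy $\psi_t$ of $\R^N$, $t_0\leq t\leq t_m$, such that
\[
U_\rho=\psi_t^{-1}\{f_t\leq\gamma_\rho(t)\}
\]
is independent of $t\in J_\rho$. Each $U_\rho$ is a half-space outside a compact set. Put $V_\rho=\R^N\setminus U_\rho$. We base all the $U_\rho$ at one point far down the $x_1$-axis, and all the $V_\rho$ at one point far up. The inclusions make $U$ a strict diagram of pointed spaces. What follows holds for any such choices.

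\begin{lemma}\label{simple}
The diagram $\Sigma^{-s}\Sigma^\infty U$ is simple.
\end{lemma}

\paragraph{Proof.} Condition (S1) is the handle attachment theorem. Near the time of a crossing, the slab between $\gamma_\rS$ and $\gamma_\rN$ has two critical points, with disjoint descending disks that reach the lower level. These disks split $U_\rN/U_\rS$ into two spheres, which are the images of $U_\rW/U_\rS$ and $U_\rE/U_\rS$. This gives (S2). Finally, the sets $\{f_t\leq\gamma_\rho(t)\}$ form a fiber bundle over $I_\rho$. If $\rho$ is unbounded, one of the fibers is a half-space, which gives (S3). \hfill$\square$

\medskip
Write $\widetilde S$ for singular chains relative to the base point. The next formula is the diagram version of Shende's description of generating family homology \cite{Sh}.

\begin{proposition}\label{gfh}
$\GH_j(F;\Z)\cong\Ext^{1-j}(\widetilde SU,\widetilde SU)$.
\end{proposition}

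\paragraph{Proof.} Excision, Proposition \ref{tame} and Alexander duality give
\begin{equation}\label{alex}
\GH_j(F;\Z)\cong\widetilde H_{j+N}(w\leq\delta)\cong\widetilde H^{N-j}(w>\delta)\cong\widetilde H^{N-j}(w>0).
\end{equation}
The last step uses that $(0,\delta]$ contains no critical values.

Let $O_\rho$ be the set of $(x,y,t)$ such that $f_t(y)<z<f_t(x)$ for some $(t,z)\in\rho$. These sets form an open cover of $\{w>0\}$ with nerve $\cN$. For a simplex $\sigma$, let $I_\sigma$, $J_\sigma$ and $O_\sigma$ be the corresponding intersections over $\rho\in\sigma$. Then
\[
O_\sigma=\{t\in I_\sigma,\ f_t(y)<f_t(x),\ f_t(y)<u_{\min\sigma}(t),\ f_t(x)>l_{\max\sigma}(t)\}.
\]
Move $x$ up and $y$ down along the gradient of $f_t$. This flow preserves $O_\sigma$ and its subset
\[
O'_\sigma=\{t\in I_\sigma,\ f_t(y)\leq\gamma_{\min\sigma}(t),\ f_t(x)>\gamma_{\max\sigma}(t)\}.
\]
Since regions contain no critical values, it carries every compact subset of $O_\sigma$ into $O'_\sigma$. Hence $O'_\sigma\subset O_\sigma$ is a weak equivalence. The set $O'_\sigma$ is a fiber bundle over $I_\sigma$, and $\psi_t$ identifies its part over $J_\sigma$ with $V_{\max\sigma}\times U_{\min\sigma}\times J_\sigma$. All these maps commute with passage to faces of $\sigma$. So the Mayer--Vietoris double complex of the cover is quasi-isomorphic to the sum over $\sigma$ of the singular chains of $V_{\max\sigma}\times U_{\min\sigma}$.

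By the Eilenberg--Zilber theorem, these chains split naturally, up to quasi-isomorphism, as
\[
\Z\ \oplus\ \widetilde SU_{\min\sigma}\ \oplus\ \widetilde SV_{\max\sigma}\ \oplus\ (\widetilde SV_{\max\sigma}\otimes\widetilde SU_{\min\sigma}).
\]
The first summands give the homology of $\cN$, which is a cone on the top region. The second summands form an acyclic complex. To see this, filter by the number of strands below $\min\sigma$. The simplices with a given minimum cancel in pairs, by adding or deleting the top region. The only exception is the top region itself, whose $U$ is contractible. The third summands are treated symmetrically. Thus the fourth summands compute the reduced homology of $\{w>0\}$.

Choose an integral cocycle generating $H^{N-1}(\{x\neq y\},\{x_1>y_1\})$, where $x,y\in\R^N$. By the choice of base points, evaluating it on cross products defines pairings between $\widetilde SV_\rho$ and $\widetilde SU_\rho$ that are compatible with inclusions. By Alexander duality they give quasi-isomorphisms, natural in $\rho$, from $\widetilde SU_\rho$ to $\Hom(\widetilde SV_\rho,\Z)$ shifted by $N-1$. Dualizing the fourth summands therefore yields the complex (\ref{ext}), and
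\[
\widetilde H^i(w>0)\cong\Ext^{i-N+1}(\widetilde SU,\widetilde SU).
\]
Combine this with (\ref{alex}). \hfill$\square$

\section{Lifting an integral augmentation to spectra}

\begin{theorem}\label{lift}
For every integral augmentation $\eps$ there is a simple diagram of spectra $X$ with $H\Z\wedge X\simeq C^\eps$.
\end{theorem}

\paragraph{Outline of proof.} Lifting $C^\eps$ one crossing at a time would meet obstructions in all the stable stems. Instead we cut $C^\eps$ along its subgroups of cycles into complexes with only three terms. A lift of a three-term complex involves only $\pi^s_0$ and $\pi^s_1=\Z_2$. Over a simplex there is exactly one lift on which $\Sq^2$ vanishes in every subquotient. These preferred lifts agree on common faces, so they glue. Finally the pieces are reassembled by a single cofiber, which requires no further compatibility.

\subsection{Diagrams of lattices}

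A {\it lattice diagram}, on $\cN$ or on one of the simplices $\Pi_r,\Pi_r^\circ$, is a strict diagram $A$ of finitely generated free abelian groups and split injections, with $A_\rho=0$ at the bottom region. Put $\bar A=A\otimes\Z_2$. A {\it lift} of $A$ is a diagram $\widetilde A$ whose terms are finite wedges of copies of $\Sph$, together with an isomorphism $\pi_0\widetilde A\cong A$.

On a simplex, $A$ is a filtered group. The {\it level} of an element is the least $\rho$ for which it lies in $A_\rho$. Choose a basis adapted to the filtration. To a basis vector of level $\rho$ associate the diagram equal to $\Sph$ from $\rho$ upward and to $0$ below $\rho$. Maps from this diagram to any $Y$ are the same as maps $\Sph\to Y_\rho$. The wedge of these diagrams is a lift of $A$, and it maps by an equivalence to every other lift. Consequently, on a simplex, homotopy classes of maps are given by
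\begin{equation}\label{maps}
[\widetilde A,\widetilde B]=\Hom(A,B),\qquad[\widetilde A,\Sigma^{-1}\widetilde B]=\Hom(\bar A,\bar B).
\end{equation}
Here $\Hom$ means filtration preserving homomorphisms, and the second equality uses the generator $\eta$ of $\pi_1^s$.

By the first equality and gluing, {\it any two lifts of a lattice diagram on $\cN$ are related by an equivalence inducing the identity on $\pi_0$.}

\subsection{Complexes with three terms}

Let $A\xrightarrow{\alpha}B\xrightarrow{\beta}D$ be maps of lattice diagrams with $\beta\alpha=0$. A {\it lift} of this complex consists of:

\smallskip
(1) lifts $\widetilde A,\widetilde B,\widetilde D$ and a map $\widetilde\beta\colon\widetilde B\to\widetilde D$ inducing $\beta$, with fiber sequence
\[
\Sigma^{-1}\widetilde D\xrightarrow{\ \iota\ }P\xrightarrow{\ \pi\ }\widetilde B\xrightarrow{\ \widetilde\beta\ }\widetilde D;
\]

(2) a map $\widetilde\alpha\colon\widetilde A\to P$ such that $\pi\widetilde\alpha$ induces $\alpha$.

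\smallskip\noindent
An {\it isomorphism} of lifts is an equivalence of these data inducing the identity on $A$, $B$ and $D$.

Let $T$ be the suspension of the cofiber of $\widetilde\alpha$. For $\rho\leq\rho'$ the spectrum $T_{\rho\rho'}=T_{\rho'}/T_\rho$ has cells in dimensions $2,1,0$, and its mod $2$ cellular complex is
\[
\bar A_{\rho'}/\bar A_\rho\to\bar B_{\rho'}/\bar B_\rho\to\bar D_{\rho'}/\bar D_\rho.
\]
Let $\Sq_*\colon H_2(T_{\rho\rho'};\Z_2)\to H_0(T_{\rho\rho'};\Z_2)$ be the transpose of $\Sq^2$. We call the lift {\it untwisted} if $\Sq_*=0$ for all $\rho\leq\rho'$.

\begin{lemma}\label{key}
On a simplex, every three-term complex of lattice diagrams has an untwisted lift, unique up to isomorphism.
\end{lemma}

\paragraph{Proof.} By (\ref{maps}), the data (1) exist and are unique up to isomorphism, so we fix them. Since $\beta\alpha=0$, a map $\widetilde\alpha$ exists. Up to homotopy, the other choices are $\widetilde\alpha+\iota\theta$ with $\theta\in\Hom(\bar A,\bar D)$.

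Replacing $\widetilde\alpha$ by $\widetilde\alpha+\iota\theta$ adds to $\Sq_*$ the map $\theta_*\colon[a]\mapsto[\theta a]$. Indeed, attach to $\Sigma P$ two copies of the $2$-cells, one along $\widetilde\alpha$ and one along $\iota\theta$. The new $T$ maps to the result by the identity on $\Sigma P$ and the diagonal on the $2$-cells. The assertion now follows from naturality and the fact that $\Sq^2$ detects $\eta$.

By Gaussian elimination, as in \cite{Ba}, choose adapted bases of $\bar A$ and $\bar B$ such that $\bar\alpha$ kills some basis vectors and sends the others to distinct basis vectors. For a basis vector $a$ of $\bar A$, let $a_+$ be its level and $a_-\leq a_+$ the level of $\bar\alpha a$. If $\bar\alpha a=0$, then $a_-$ is the bottom region. The group $H_2(T_{\rho\rho'};\Z_2)$ has as a basis those $a$ for which
\[
a_-\leq\rho<a_+\leq\rho'.
\]
Each of these is the image of the class $[a]\in H_2(T_{a_-a_+};\Z_2)$ under the natural map $T_{a_-a_+}\to T_{\rho\rho'}$. Note also that
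\begin{equation}\label{H0}
H_0(T_{a_-a_+};\Z_2)=\bar D_{a_+}\big/(\bar D_{a_-}+\bar\beta\bar B_{a_+}).
\end{equation}

{\it Existence.} For each basis vector $a$, choose $\theta(a)\in\bar D_{a_+}$ representing $\Sq_*[a]$ in (\ref{H0}). If $a_-=a_+$, take $\theta(a)=0$. Then $\theta$ preserves the filtrations. Both $\theta_*$ and $\Sq_*$ commute with the natural maps between subquotients, so they agree on every $T_{\rho\rho'}$. Hence $\widetilde\alpha+\iota\theta$ is untwisted.

{\it Uniqueness.} Suppose that $\widetilde\alpha$ and $\widetilde\alpha+\iota\theta$ are both untwisted. Then $\theta_*=0$ on every subquotient. By (\ref{H0}) we can write
\[
\theta(a)=d_a+\bar\beta b_a,\qquad d_a\in\bar D_{a_-},\quad b_a\in\bar B_{a_+},
\]
and $d_a=0$ if $\bar\alpha a=0$. Define $u\colon\bar A\to\bar B$ by $u(a)=b_a$. Define $v\colon\bar B\to\bar D$ by $v(\bar\alpha a)=d_a$, and by zero on the remaining basis vectors. Both maps preserve the filtrations, and $\theta=\bar\beta u+v\bar\alpha$.

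The term $\bar\beta u$ has no effect, because $\iota\circ\Sigma^{-1}\widetilde\beta$ is null. By (\ref{maps}), $v$ is an element of $\pi_1$ of the space of maps $\widetilde B\to\widetilde D$, so it gives a self-homotopy of $\widetilde\beta$. Together with the identity maps of $\widetilde B$ and $\widetilde D$, this is an automorphism of the data (1). It acts on $P$ by $1+\iota v\pi$, and so it carries $\widetilde\alpha$ to $\widetilde\alpha+\iota v\bar\alpha$. Thus the two lifts are isomorphic. \hfill$\square$

\begin{proposition}\label{three}
Every three-term complex of lattice diagrams on $\cN$ has a lift.
\end{proposition}

\paragraph{Proof.} Take an untwisted lift on each $\Pi_r$. The restrictions to $\Pi_r^\circ$ of the lifts on $\Pi_{r-1}$ and $\Pi_r$ are untwisted, so they are isomorphic by Lemma \ref{key}. Glue along these isomorphisms. \hfill$\square$

\subsection{Reassembling the complex}

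\paragraph{Proof of Theorem \ref{lift}.} Let $C^{(i)}$ be the degree $i$ part of $C^\eps$, and let $Z^{(i)}\subset C^{(i)}$ be the diagram of cycles. Both are lattice diagrams. For $Z^{(i)}$ this holds because $Z^{(i)}_{\rho'}/Z^{(i)}_\rho$ embeds in the free group $C^{(i)}_{\rho'}/C^{(i)}_\rho$. Apply Proposition \ref{three} to each of the complexes
\[
Z^{(i)}\hookrightarrow C^{(i)}\xrightarrow{\ d\ }Z^{(i-1)}.
\]
The two lifts of $Z^{(i)}$ that occur can be identified, by the last statement of Section 5.1. We obtain diagrams of finite spectra and maps
\[
\widetilde Z^{(i)}\xrightarrow{\ \widetilde\alpha\ }P^{(i)}\xleftarrow{\ \iota\ }\Sigma^{-1}\widetilde Z^{(i-1)}.
\]
Let $X$ be the cofiber of the map
\begin{equation}\label{assemble}
\bigvee_i\Sigma^i\widetilde Z^{(i)}\longrightarrow\bigvee_i\Sigma^iP^{(i)}
\end{equation}
whose components on $\Sigma^i\widetilde Z^{(i)}$ are $\Sigma^i\widetilde\alpha$, into $\Sigma^iP^{(i)}$, and $-\Sigma^{i+1}\iota$, into $\Sigma^{i+1}P^{(i+1)}$.

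Now smash with $H\Z$. A lift of a lattice diagram becomes that lattice diagram, placed in degree $0$. Between diagrams in degree $0$, maps are determined by their effect on homology, and negative Ext groups vanish. Hence $H\Z\wedge\Sigma^iP^{(i)}$ is the two-term complex $Q^{(i)}=[C^{(i)}\to Z^{(i-1)}]$ in degrees $i$ and $i-1$, and $\iota$ and $\widetilde\alpha$ become the evident inclusions. Any suspension signs can be absorbed by changing the signs of summands in (\ref{assemble}), since its components form a zigzag. So (\ref{assemble}) becomes the first map in the sequence of strict diagrams
\[
0\to\bigoplus_iZ^{(i)}[i]\to\bigoplus_iQ^{(i)}\to C^\eps\to0.
\]
In degree $i$ this sequence is $Z^{(i)}\to C^{(i)}\oplus Z^{(i)}\to C^{(i)}$, with maps $z\mapsto(z,-z)$ and $(c,z)\mapsto c+z$. It is exact, so $H\Z\wedge X\simeq C^\eps$.

Finally, the terms of $X$ are finite spectra. By the Hurewicz and Whitehead theorems, conditions (S1)--(S3) for $X$ follow from those for $C^\eps$. \hfill$\square$

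\section{Construction of a generating family for a diagram of spectra}

The passage from spectra to functions is in the spirit of the general classification in \cite{CS}. For a one-dimensional base there is a direct argument by general position, which we now give.

Choose $s$ and then $N$ so large that the numbers $\mu+s$ lie in an interval $[\lambda_-,\lambda_+]$ with
\begin{equation}\label{range}
3\leq\lambda_-,\qquad\lambda_+\leq2\lambda_--2,\qquad N\geq2\lambda_++4.
\end{equation}
Let $f\colon\R^N\to\R$ be a Morse function, equal to $x_1$ outside a compact set, with all indices in $[\lambda_-,\lambda_+]$. For a regular value $a$ put $U^a=\{f\leq a\}$ and $Y^a=\{f=a\}$. The set $U^a$ is obtained from a half-space by attaching cells of dimension at least $\lambda_-$. Up to homotopy it is also obtained from $Y^a$ by attaching cells of dimension at least $N-\lambda_+$. Therefore both $U^a$ and $Y^a$ are $(\lambda_--1)$-connected.

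\begin{lemma}\label{cross}
Let $a<b<c$ be regular values. Suppose that $f^{-1}[a,b]$ contains just one critical point $p'$, and $f^{-1}[b,c]$ just one critical point $p$, of index $i$. Let $\kappa\in\pi^s_i(U^c/U^a)$ map to a generator of $\pi_i^s(U^c/U^b)=\Z$. Then there is a deformation of $f$, supported in the interior of $f^{-1}[a,c]$ and keeping the same nondegenerate critical points, such that:

{\rm(i)} the values at $p$ and $p'$ cross once, transversally;

{\rm(ii)} if $U'$ is a sublevel set of the final function at a level between these two values, then $S^i\simeq U'/U^a\to U^c/U^a$ represents $\kappa$, for a suitable orientation.
\end{lemma}

\paragraph{Proof.} Put $W=f^{-1}[a,c]$ and $W'=f^{-1}[a,b]$. Choose a gradient-like vector field equal to $\partial/\partial x_1$ outside a compact set. Let $D$ be the descending disk of $p$ down to $Y^b$, and $D'$ that of $p'$ down to $Y^a$.

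By (\ref{range}) and the theorems of Blakers--Massey and Freudenthal,
\[
\pi_i(W,Y^a)\cong\pi_i^s(U^c/U^a).
\]
With a suitable orientation of $D$, the image of $\kappa$ in $\pi_i(W,W')=\Z$ is $[D]$. Hence there is a homotopy $h\colon S^{i-1}\times[0,1]\to W'$, from $\partial D$ to a map into $Y^a$, such that $D\cup h$ represents $\kappa$.

Since $2\lambda_+<N-1$, we may assume that $h$ misses $D'$. The upward flow then pushes $h$ to a homotopy $h'$ in $Y^b$. It starts at $\partial D$ and ends at a map that misses the ascending sphere of $p'$. The class $\kappa$ is represented by the union of $D$, $h'$, and the flow lines from the end of $h'$ down to $Y^a$.

Since $\dim Y^b\geq2i$, a small perturbation makes $h'$ an isotopy of embeddings. Extend it to a compactly supported isotopy of $Y^b$, and insert this isotopy into the flow in a collar of $Y^b$ \cite[Lemma 4.7]{Mi}. For the new gradient-like field $\xi$, no trajectory joins $p$ and $p'$, and the descending disk of $p$ reaches $Y^a$ and represents $\kappa$.

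We now rearrange the critical values as in \cite[Theorem 4.1]{Mi}. Choose a compactly supported function $\chi\colon W\to[0,1]$ that is constant along trajectories of $\xi$. We take it equal to $1$ near the trajectories to or from $p$, and equal to $0$ near those to or from $p'$. Choose a diffeomorphism $g$ of $[a,c]$ that is the identity near the endpoints, is a translation near $f(p)$, and satisfies $g(f(p))<f(p')$. Set
\[
f^u=f+u\chi\cdot(g\circ f-f),\qquad0\leq u\leq1.
\]
Then $\xi f^u=(1-u\chi+u\chi\,g'(f))\,\xi f$, so $\xi$ is gradient-like for every $f^u$. The value at $p'$ is fixed and the value at $p$ decreases linearly, which gives (i). The set $U'$ deformation retracts to the union of $U^a$ with the descending disk of $p$, which gives (ii). \hfill$\square$

\begin{theorem}\label{realize}
Let $X$ be a simple diagram of spectra for the plat front $L$. There is a generating family $F$ whose front is a plat with the same crossings and potential as $L$, and whose diagram of sublevel sets satisfies $\Sigma^\infty U\simeq\Sigma^sX$.
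\end{theorem}

\paragraph{Proof.} We build $f_t$ from left to right, keeping it independent of $t$ near the ends of each stage.

{\it Left cusps.} Begin with $f_t=x_1$. Use (M1) simultaneously in $n$ disjoint slabs to create critical points of indices $\mu+s$. This defines $f_t$ for $t\leq t_0$. Choose a regular value $\gamma_\rho$ for each $\rho\in\Pi_0$, and let $U_\rho$ be the corresponding sublevel set. As in Lemma \ref{extend}(i), $\Sigma^\infty U\simeq\Sigma^sX$ over $\Pi_0$.

{\it Crossings.} Suppose that $f_t$ is defined for $t\leq t_{r-1}$ and that we have an equivalence over $\cN_{r-1}$. It turns the map $X_\rE/X_\rS\to X_\rN/X_\rS$ into a class $\kappa\in\pi^s_i(U_\rN/U_\rS)$, where $i$ is the index on strand $k$. By (S2), $\kappa$ satisfies the hypothesis of Lemma \ref{cross}. Use that lemma to define $f_t$ on $[t_{r-1},t_r]$, and put $U_\rE=U'$. The sublevel sets $U_\rho$ with $\rho\in\Pi_r^\circ$ do not move. By Lemma \ref{extend}(ii), the equivalence extends over $\cN_r$.

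{\it Right cusps.} By (S3), the sets $U_\rho$ for the unbounded regions of $\Pi_m$ are acyclic. Each of the $n$ slabs between them therefore satisfies (M2). Cancel the $n$ pairs simultaneously. Then use (M3) to return to the function $x_1$.

The result is a generating family with the required front. The $U_\rho$ form its diagram of sublevel sets, with $\gamma_\rho$ constant on $J_\rho$ and $\psi_t$ the identity. \hfill$\square$

\begin{theorem}\label{main}
Let $\ell$ be a Legendrian link with a Maslov potential. For every generating family $F$ there is an integral augmentation $\eps$, and for every integral augmentation $\eps$ there is a generating family $F$, such that $\GH_*(F;R)\cong H^\eps_*(\ell;R)$ for all commutative rings $R$.
\end{theorem}

\paragraph{Proof.} By the universal coefficient theorem it suffices to treat $R=\Z$. By Theorems \ref{invH} and \ref{invG} we may assume that the front is a plat. We may also replace it by any plat with the same crossings and potential, since the two links are Legendrian isotopic.

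Given $F$, Lemma \ref{simple} and Proposition \ref{aug} provide $\eps$ with $\widetilde SU\simeq\Sigma^sC^\eps$. Given $\eps$, Theorems \ref{lift} and \ref{realize} provide $F$ with the same property. In both cases Propositions \ref{gfh} and \ref{lch} give
\[
\GH_j(F;\Z)\cong\Ext^{1-j}(C^\eps,C^\eps)\cong H^\eps_j(\ell;\Z).\eqno\square
\]

\paragraph{Remark.} The proof gives more than an isomorphism of homology groups. The generating family realizes the whole diagram $C^\eps$, which is the sheaf associated with the augmentation.

\section{The reverse inclusion holds for exactly three rings}

\begin{theorem}\label{rings}
If $R$ is $\Z$, $\Z_2$ or $\Z_3$, then every Legendrian link with a Maslov potential satisfies $\{\GH_*(F;R)\}=\{H^\eps_*(\ell;R)\}$, where $\eps$ runs over all $R$-valued augmentations. For every other nonzero commutative ring there is a Legendrian knot for which the left-hand side is a proper subset of the right-hand side.
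\end{theorem}

By Theorem \ref{main}, the left-hand side consists of the homologies of integral augmentations. It remains to compare these with the homologies of $R$-valued augmentations.

\subsection{Lifting augmentations modulo 2 and 3}

The next argument is a version of the decomposition of augmentations according to normal rulings \cite{H,HR2}.

\begin{lemma}\label{modp}
For $p=2$ or $3$, every $\Z_p$-valued augmentation $\bar\eps$ of a plat is the reduction of an integral augmentation.
\end{lemma}

\paragraph{Proof.} We choose $\eps(q_r)\equiv\bar\eps(q_r)$ inductively so that $C$ has an {\it elementary basis} over each $\Pi_r$. By this we mean a homogeneous basis $b_1,\dots,b_{2n}$, with $b_i\equiv\pm\bar e^r_i$ modulo later vectors, that is partitioned into pairs with $db_i=\pm b_j$. Over $\Pi_0$ we take $\bar e^0$. The existence of such a basis implies $\eps(a^r_{i,i+1})\in\{0,\pm1\}$ for all $i$.

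Suppose that $b$ is elementary over $\Pi_{r-1}$. The number $\eps(a^{r-1}_{k,k+1})$ vanishes modulo $p$, so it is zero, and $b_k,b_{k+1}$ are not paired. The complex $C^\eps_\rE$ will be spanned by $C^\eps_\rS$ and a vector
\[
b'_{k+1}=b_k+c\,b_{k+1}.
\]
Here $c=0$ if $|q_r|\neq0$. Otherwise $c=c_0\pm\eps(q_r)$ with $c_0$ independent of our choice. Since $\{0,\pm1\}$ maps onto $\Z_p$, we can arrange $c\in\{0,\pm1\}$. If $c=0$, interchange $b_k$ and $b_{k+1}$. If $c=\pm1$, either of $b_k,b_{k+1}$ may serve as $b'_k$, and there are three cases.

{\it Case} 1. Exactly one of $b_k,b_{k+1}$ is a cycle. Take it as $b'_k$.

{\it Case} 2. Neither is a cycle. Let their partners be $b_i,b_j$, named so that $i<j$. Take the partner of $b_j$ as $b'_k$, and replace $b_i$ by $db'_{k+1}=\pm b_i\pm b_j$.

{\it Case} 3. Both are cycles. Again let their partners be $b_i,b_j$ with $i<j$. Take the partner of $b_j$ as $b'_k$, and replace $b_i$ by the vector $\pm b_i\pm b_j$ whose boundary is $b'_{k+1}$.

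In each case the new basis is elementary over $\Pi_r$. At the right end, each $\eps(a^m_{2j-1,2j})$ lies in $\{0,\pm1\}$ and is nonzero modulo $p$. So it is a unit, and $\eps$ is an augmentation. \hfill$\square$

\subsection{From links to knots}

\begin{lemma}\label{knot}
For every link $\ell$ with a Maslov potential there is a knot $\ell'$ such that, for every $R$, the sets $\{H^\eps_*(\ell;R)\}$ and $\{H^\eps_*(\ell';R)\}$ agree after discarding degrees $0$ and $1$. The same holds if only integral augmentations are used.
\end{lemma}

\paragraph{Proof.} It suffices to join two components of $\ell$ and repeat. First Reidemeister moves create right cusps of any desired potential on a given component, and second Reidemeister moves permute the right cusps of a plat. So we may assume that right cusps $j$ and $j+1$ belong to different components, and that the potential of strand $2j$ exceeds that of strand $2j+1$ by some $h\geq2$.

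After the last crossing, insert $h$ left cusps one above another between strands $2j$ and $2j+1$. This gives $h+2$ adjacent pairs of strands. Cross the lower strand of each pair with the upper strand of the next, and close up with right cusps. The potential extends so that the new crossings $c_0,\dots,c_h$ have degree $0$. The two components are now joined.

By (\ref{basis}), $\partial c_i=0$. The differentials of the $h+2$ right cusps involved are, apart from their base point terms,
\[
a^m_{2j-1,2j}\,c_0,\qquad-c_{i-1}c_i\quad(1\leq i\leq h),\qquad-c_h\,a^m_{2j+1,2j+2}.
\]
All other differentials are unchanged. Hence an augmentation of the new link amounts to an augmentation of $\ell$ and a choice of units $\eps(c_i)$. The two linearized complexes differ only by the new cycles $\hat c_i$ in degree $0$ and by the cusp generators in degree $1$, and cusp generators occur in no boundary. So their homologies agree outside degrees $0$ and $1$, with any coefficients. \hfill$\square$

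\subsection{Two examples}

We use widely separated Maslov potentials to isolate part of the linearized complex. Related constructions appear in the study of bilinearized homology \cite{BCh} and of torsion \cite{LN,BCo}.

We need the DGA of a link made of parallel copies of a link with one base point per component \cite[Proposition 4.14]{NRSSZ}. Each Reeb chord $a$ gives a square matrix $A=(a^{ij})$ of generators of degree $|a|$, with rows and columns indexed by the copies. Each component gives a diagonal matrix $\Delta$ of base point variables, an upper unitriangular matrix $X=(x^{ij})$ of degree $0$, and a strictly upper triangular matrix $Y=(y^{ij})$ of degree $-1$. The differential is
\[
\partial A=\Phi(\partial a)+YA-(-1)^{|a|}AY,\qquad\partial X=\Delta^{-1}Y\Delta X-XY,\qquad\partial Y=Y^2.
\]
Here $\Phi$ is the algebra map with $\Phi(a)=A$ and $\Phi(\tau)=\Delta X$. The two matrices $Y$ in the first formula belong to the components containing the ends of $a$. Shifting the potential of copy $i$ by $s_i$ adds $s_i-s_j$ to the degrees of the $(i,j)$ entries. Odd shifts may also change the signs of individual monomials.

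\paragraph{Example A.} Take four copies of the unknot, whose DGA has $\partial a=\tau+1$. Number them $0,1,2,3$ and use the shifts $-9,2,1,0$. Then $y^{12}$ and $y^{23}$ have degree $0$; put $u=\eps(y^{12})$ and $v=\eps(y^{23})$. Since $\partial y^{13}=\pm y^{12}y^{23}$, every augmentation has $uv=0$.

Conversely, any $u,v\in R$ with $uv=0$ occur. Send the base point variables to $-1$ and all remaining generators to $0$. The generators of degree $1$ are the $a^{ii}$, $y^{13}$, $x^{12}$ and $x^{23}$. The equation $\eps\partial=0$ is immediate for the $a^{ii}$ and $y^{13}$. For $x^{12}$ and $x^{23}$ it follows, whatever the signs, by applying $\eps$ to $\partial^2a^{12}=\partial^2a^{23}=0$.

The only generators of degree above $3$ are $a^{10},a^{20},a^{30}$, in degrees $12,11,10$. For any augmentation their linearized differentials are $\pm u\,a^{20}$, $\pm v\,a^{30}$ and $0$. Thus
\begin{equation}\label{exA}
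H^\eps_{12}=\{r\in R\mid ru=0\},\qquad H^\eps_{10}=R/(v).
\end{equation}

\paragraph{Example B.} The plat with four strands, potentials $1,0,0,-1$, and two crossings between the middle strands is a Hopf link. It has
\[
\partial z_1=\tau_1+1+q_1q_2,\qquad\partial z_2=\tau_2+1+q_2q_1.
\]
An augmentation determines a unit $\eps(1+q_1q_2)$. Every unit occurs, as one sees by taking $\eps(q_1)=1$.

Take three copies, with shifts $s_1,s_2,s_3=0,10,30$. No generator joining different copies has degree $0$ or $1$. So an augmentation is a triple $\eps_1,\eps_2,\eps_3$ of augmentations of the Hopf link, with units $u_1,u_2,u_3$. For $i>j$, the linearized complex in degrees $s_i-s_j+1$ and $s_i-s_j$ is
\[
\partial z_1^{ij}=\eps_j(q_2)\,q_1^{ij}+\eps_i(q_1)\,q_2^{ij},\qquad
\partial z_2^{ij}=\eps_i(q_2)\,q_1^{ij}+\eps_j(q_1)\,q_2^{ij},
\]
and there are no generators in the neighboring degrees. The determinant is $u_j-u_i$. Hence, if $R$ is an integral domain,
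\begin{equation}\label{exB}
H^\eps_{11}=H^\eps_{21}=H^\eps_{31}=0\quad\Longleftrightarrow\quad u_1,u_2,u_3\text{ are distinct in }R.
\end{equation}

\paragraph{Proof of Theorem \ref{rings}.} The equality for $\Z$ is Theorem \ref{main}. For $\Z_2$ and $\Z_3$ it follows from Theorem \ref{main} and Lemma \ref{modp}, after an isotopy to plat position.

Now let $R\neq0$, and suppose that equality holds over $R$ for all knots. By Theorem \ref{main} and Lemma \ref{knot}, each $R$-valued augmentation in Examples A and B has, in degrees at least $2$, the same homology as some integral augmentation.

For an integral augmentation in Example A, either $u=0$ or $v=0$. So one of the two modules in (\ref{exA}) is isomorphic to $R$. If $R$ had nonzero elements $u,v$ with $uv=0$, the corresponding modules would be annihilated by $u$ and by $v$, and neither would be isomorphic to $R$. Hence $R$ is an integral domain.

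For an integral augmentation in Example B, each $u_i$ is $\pm1$, so two of them coincide. By (\ref{exB}), $R$ has at most two units. As $R$ is a domain, its units are $\pm1$.

Finally, use Example A with $u=0$ and $v\in R$ arbitrary. We get $R/(v)\cong R/(n)$ for some integer $n$. Comparing annihilators gives $(v)=(n)$, and so $v=\pm n$. Thus $R$ is a quotient of $\Z$ that is a domain with at most two units. It is therefore $\Z$, $\Z_2$ or $\Z_3$. \hfill$\square$

\end{document}
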